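\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{intro}[2]{\par\medskip\noindent\textbf{#1~\ref{#2}.}\itshape}{\par\medskip}

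\title[Surfaces of finite total curvature]{The absolutely continuous spectrum of surfaces of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Laplacian of every complete noncompact surface of nonnegative curvature has absolutely continuous spectrum $[0,\infty)$, and we compute its multiplicity. If the curvature is merely integrable and the Cohn-Vossen inequality is strict, we show that the absolutely continuous part is unitarily equivalent to the Laplacian of the Euclidean plane. No symmetry, pointwise decay or boundedness of the curvature is assumed. The proof combines a conformal perturbation with a commutator that is positive modulo the trace class. Finally, we show that the first result fails for nonnegative Ricci curvature already in dimension three.
\end{abstract}

\maketitle

\section*{Introduction}

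For a complete noncompact Riemannian manifold $(M,g)$ of nonnegative Ricci curvature, the spectrum of the Laplacian $H_g$ is known as a set: it is $[0,\infty)$ \cite{Wang,LZ}. This does not tell us whether there are any scattering states. These are described by the absolutely continuous part of $H_g$, about which much less is known.

The spectral type under nonnegative curvature has been studied since the work of Escobar \cite{Esc}, Escobar and Freire \cite{EF}, and Donnelly and Garofalo \cite{DG}. There are two main methods for producing absolutely continuous spectrum. The first uses a vector field whose commutator with $H_g$ is positive; see Xavier \cite{Xav}, Donnelly \cite{Don}, Kumura \cite{Kum}, and Ito and Skibsted \cite{IS}. It requires \emph{pointwise} control of higher derivatives of an exhaustion function, which a sign condition on the curvature does not supply.

The second method is trace class scattering theory, developed for general manifolds in \cite{MS,HPW,GT}. Bei, G\"uneysu and M\"uller \cite{BGM} treated the Hodge-Laplacian under conformal perturbations in this way. Here \emph{integral} conditions suffice, but one needs a reference metric with known spectrum whose deviation from $g$ is integrable. This is much stronger than integrability of the curvature. On a conical end, a lump of curvature of mass $\kappa$ at distance $r$ moves the conformal factor away from its rotational average by about $\kappa$, on a set of area about $r^2$.

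These methods leave the following problem, which to our knowledge has been open even for convex surfaces in $\R^3$:

\medskip
\noindent\emph{Does nonnegative curvature, with no further assumption at infinity, force the Laplacian to have absolutely continuous spectrum?}
\medskip

We answer this question for surfaces, within the larger class of complete surfaces with $\int|K|\,dA<\infty$. By Huber's theorem, each of the finitely many ends $\En$ of such a surface has the form $e^{2w}(dt^2+d\theta^2)$, with $t>0$ and $\theta\in\R/2\pi\Z$. Let $\bar w(t)$ be the mean of $w(t,\cdot)$. The limit $a=\lim_{t\to\infty}\bar w'(t)\ge0$ exists, and $2\pi a$ is the angle of the end at infinity. We call $\En$ \emph{expanding} if $a>0$, or if $K\geq0$ near infinity in $\En$. An expanding end has a \emph{radius} $\rho=\lim_{t\to\infty} e^{\bar w(t)}\in(0,\infty]$.

Let $\m(\cdot,\lambda)$ denote the multiplicity of the absolutely continuous spectrum at $\lambda$, and let $H_\En$ be the Dirichlet Laplacian of $\En$. Our main result is:

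\begin{intro}{Theorem}{main}
Let $\En$ be an expanding end of radius $\rho$ of a complete surface of finite total curvature. Then
\[
\m(H_\En,\lambda)=\#\{n\in\Z: n^2<\lambda\rho^2\}\quad\text{for almost every }\lambda>0.
\]
\end{intro}

It has the following two consequences.

\begin{intro}{Corollary}{cor:pos}
Every complete noncompact surface with $K\ge0$ has $\sigma_\ac(H_g)=[0,\infty)$. The multiplicity is the sum over the ends of the numbers in Theorem \ref{main}.
\end{intro}

\begin{intro}{Corollary}{cor:cv}
If a complete noncompact surface satisfies $\int|K|\,dA<\infty$ and $\int K\,dA<2\pi\chi(M)$, then the absolutely continuous part of $H_g$ is unitarily equivalent to the Laplacian of the Euclidean plane.
\end{intro}

Both statements also determine the absolutely continuous part of the Hodge-Laplacian. We make no claim about the singular spectrum of these surfaces. The dimension is essential:

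\begin{intro}{Theorem}{three}
There is a complete metric on $\R^3$ with $\Ric\ge0$ whose Hodge-Laplacian has no absolutely continuous spectrum in any degree.
\end{intro}

Thus, for Ricci curvature in dimension $m\geq2$, the answer to the above question is positive precisely when $m=2$.

Let us describe the proof of Theorem \ref{main}. The idea that we take from \cite{BGM}, which builds on \cite{HPW}, is to absorb all derivatives of an error term into resolvents. Its trace norm is then bounded by two Hilbert--Schmidt norms of the form $\|u(H+1)^{-1}\|_2$, and so by an integral of its coefficients. We use this twice. First, an integrable, possibly unbounded, conformal perturbation smooths the curvature at unit scale. The resulting metric is still far from any model.

Second, we apply the same estimate to commutators instead of differences of Laplacians. In dimension two, curvature is the differential of a connection form. We choose a frame whose connection form spreads each element of positive curvature over a narrow cone pointing inward, and each element of negative curvature over a narrow cone pointing outward. This yields vector fields $Z$ whose flows expand in the directions at about $45^\circ$ to $Z$. A suitable function of the generator of such a flow then has a commutator that is positive modulo the trace class (Proposition \ref{comm}). An inequality of Berger--Shaw type \cite{BS,Voi} converts this into a lower bound for the multiplicity.

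Section \ref{sec:1} collects facts on finite total curvature and conformal perturbations. Section \ref{sec:2} constructs the smoothed metric and the vector fields, and Section \ref{sec:3} proves Theorem \ref{main}. Section \ref{sec:4} contains the corollaries and the three-dimensional example. Two abstract commutator lemmas are proved in the appendix.

\section{Setting and some facts on surfaces of finite total curvature}\label{sec:1}

Metrics are smooth. Surfaces are connected and, unless stated otherwise, oriented. We write $K$ for the Gauss curvature, $dA$ for the area measure, and $H_g\geq0$ for the Friedrichs realization of the Laplacian on functions. For a self-adjoint operator $S$, let $E_S$ be its spectral measure and $\m(S,\cdot)$ the multiplicity function of its absolutely continuous part. This function is defined almost everywhere and determines that part up to unitary equivalence. The Schatten classes are denoted by $\J^r$, with norms $\|\cdot\|_r$.

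Let $\Cy=\mathbb{C}/2\pi i\Z$ be the flat cylinder, with points $z=t+i\theta$ and distance $|z-y|$. We write $\partial^j$ for flat derivatives of order $j$, and we use $*dt=d\theta$, $*d\theta=-dt$. The function
\[
G(z)=-\tfrac1{2\pi}\log|1-e^z|
\]
is a Green function of $\Cy$. The function $G_0=G+\max\{t,0\}/2\pi$ has mean zero on each circle $t=\mathrm{const}$, and it decays exponentially with all derivatives as $|t|\to\infty$.

\begin{theorem}[Huber \cite{Hu1,Hu2}]\label{huber}
Let $(M,g)$ be a complete noncompact surface with $\int|K|\,dA<\infty$; this is automatic if $K\geq0$. Outside a compact set, $M$ is a disjoint union of finitely many ends of the form
\[
\En=\{t>0\}\subset\Cy,\qquad g=e^{2w}(dt^2+d\theta^2).
\]
Fix an end and $t_0>0$, and let $\mu$ be the restriction of $K\,dA$ to $\{t>t_0\}$. Then
\begin{equation}\label{rep}
w=G*\mu+ct+u_0\quad\text{on }\{t>t_0\},
\end{equation}
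where $c\in\R$ and $u_0$ is bounded and harmonic. Moreover $a:=c-\mu(\Cy)/2\pi\geq0$.
\end{theorem}

By Fourier expansion, the derivatives of $u_0$ are $O(e^{-t})$, and $*du_0=du_0^*$ for a function $u_0^*=O(e^{-t})$. The circular mean $\bar w$ of $w$ satisfies
\begin{equation}\label{slope}
\bar w'(t)=a+\tfrac1{2\pi}\mu\big((t,\infty)\times\R/2\pi\Z\big).
\end{equation}
So $a$ does not depend on $t_0$, and the Gauss--Bonnet theorem gives
\begin{equation}\label{gb}
2\pi\chi(M)-\int_MK\,dA=2\pi\sum_{\text{ends}}a.
\end{equation}

\begin{definition}
An end is \emph{expanding} if $a>0$, or if $K\ge0$ for all large $t$. In this case $\bar w$ is eventually nondecreasing, and $\rho:=\lim_{t\to\infty}e^{\bar w(t)}\in(0,\infty]$ is its \emph{radius}.
\end{definition}

We use Birman's decomposition principle: on a complete surface, imposing Dirichlet conditions on the boundary of a smooth compact domain does not change the absolutely continuous part, up to unitary equivalence (see \cite{Car}). Hence
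\begin{equation}\label{dec}
\m(H_g,\cdot)=\sum_{\En}\m(H_\En,\cdot),
\end{equation}
and $\m(H_\En,\cdot)$ depends only on the metric near infinity. In particular, to study one end we may cut off $w$ so that it vanishes for $t\le0$, and work on all of $\Cy$. This adds the finite number $\#\{n\in\Z:n^2<\lambda\}$ to the multiplicity.

All our Schatten class estimates come from the following one. Suppose that $\dom(H_{\tilde g})\subset L^\infty$ for a metric $\tilde g$, and put $R=(H_{\tilde g}+1)^{-1}$. Then the integral kernel of $R$ satisfies $\sup_x\int|R(x,y)|^2dA(y)<\infty$, so $\|uR\|_2\le C\|u\|_{L^2}$ for functions $u$. By interpolation and by factorizing $u$,
\begin{equation}\label{hs}
\|uR\|_r\le C\|u\|_{L^r}\quad(r\ge2),\qquad \|RuR\|_r\le C\|u\|_{L^r}\quad(r\ge1).
\end{equation}

The next result is a scalar, two-dimensional variant of the main theorem of \cite{BGM}. It allows unbounded conformal factors and assumes nothing about the curvature of the perturbed metric.

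\begin{proposition}\label{conf}
Let $g=e^{2\psi}\tilde g$ be metrics on a surface. Assume that $\dom(H_{\tilde g})\subset L^\infty$ and that $e^{4|\psi|}-1\in L^1(\tilde g)$. Then $\m(H_g,\cdot)=\m(H_{\tilde g},\cdot)$.
\end{proposition}

\begin{proof}
We work in $\mathscr H_1=L^2(\tilde g)$. The function $V=e^{2\psi}-1$ satisfies $|V|+V^2\le e^{4|\psi|}-1$. By \eqref{hs} we have $VR\in\J^2$ and $RVR\in\J^1$. Hence $W=R^{1/2}VR^{1/2}\in\J^2$, by interpolation, and $RWR\in\J^1$. The Dirichlet integral is conformally invariant, so for $u=R^{1/2}v$,
\[
\int(|du|_g^2+|u|^2)\,dA_g=\langle(1+W)v,v\rangle,\qquad\int|u|^2\,dA_g=\langle(R+W)v,v\rangle.
\]
Thus $1+W$ is nonnegative and injective. It is invertible because $W$ is compact, and so the two form domains coincide.

Let $\mathscr H_2$ be $\mathscr H_1$ with the inner product $\langle(1+W)\cdot,\cdot\rangle$, and let $I:\mathscr H_1\to\mathscr H_2$ be the identity. The resolvent $(H_g+1)^{-1}$ is unitarily equivalent to its restriction to the form domain, hence to $T=(1+W)^{-1}(R+W)$ on $\mathscr H_2$. We have
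\[
T-R=(1+W)^{-1}W(1-R)\in\J^2,\qquad T(T-R)R-RWR(1-R)\in\J^1.
\]
So $J=TIR$ satisfies $TJ-JR\in\J^1$. By Pearson's theorem \cite[Theorem XI.7]{RS}, the strong limit $\Omega$ of $e^{isT}Je^{-isR}P_\ac(R)$ as $s\to\infty$ exists. So does the corresponding limit for $J^*$, which equals $\Omega^*$. Since $J^*J-R^4$ and $JJ^*-T^4$ are compact,
\[
\Omega^*\Omega=R^4P_\ac(R),\qquad\Omega\Omega^*=T^4P_\ac(T).
\]
Both $R$ and $T$ are injective. The polar decomposition of $\Omega$ therefore gives a unitary equivalence of their absolutely continuous parts.
\end{proof}

We will check the hypothesis by Jensen's inequality, as in \cite{BM}: if $\psi=\int N_y\,d\mu(y)$ and $|\mu|(\Cy)\le1$, then
\begin{equation}\label{jensen}
e^{4|\psi|}-1\le\int\big(e^{4|N_y|}-1\big)\,d|\mu|(y).
\end{equation}

\section{Smoothing of the conformal factor and the vector fields $Z$}\label{sec:2}

In this section we fix an expanding end of infinite radius, so that $\bar w\to\infty$. We put $\eps=1/100$.

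Let $\eta$ be a smooth radial probability density supported in the unit disc, and let $\eta_s=s^{-2}\eta(\cdot/s)$ for $0<s\le1$. Then
\begin{equation}\label{N}
G-\eta_s*G=N(\cdot/s),\qquad N(z)=\frac1{2\pi}\int\log^+\frac{|y|}{|z|}\;\eta(y)\,dy .
\end{equation}
Note that $0\le 2\pi N(z)\le\log^+(1/|z|)$ and $2\pi|N(z/s)-N(z/s')|\le|\log(s/s')|$. We write $w_s=\eta_s*w$. The function $s(z)$ in the next lemma plays the role of the flat radius of a unit ball of $g$ at $z$.

\begin{lemma}\label{scale}
For large $t_1$ there is a smooth function $s:\{t\ge t_1\}\to(0,1)$ with
\[
w_{s(z)}(z)=-\log s(z),\qquad|\partial s|\le\tfrac12,\qquad s\le Ce^{-\bar w/2}.
\]
With $d_y(z):=s(y)+|z-y|$, one has $s\le d_y$ and
\begin{equation}\label{key}
\sup_y\int_{t\geq t_1} s\,d_y^{-3}\,dt\,d\theta<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=|\mu|(\Cy)$. By \eqref{rep} and \eqref{N}, for $t\geq t_0+2$ and $0<s\le1$,
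\begin{equation}\label{ws}
|s\,\partial_sw_s|\le\kappa,\qquad|\partial w_s|\le C_0\kappa/s+C,\qquad|w_1-\bar w|\le C,
\end{equation}
where $C_0$ is an absolute constant. Take $t_0$ so large that $\kappa\le1/4$ and $C_0\kappa\le1/8$. The derivative of $\log s+w_s(z)$ with respect to $\log s$ lies in $[3/4,5/4]$, and $w_1\to\infty$. So for large $t$ this function has a unique zero $s(z)$, and $s(z)\le e^{-w_1(z)/2}$. Implicit differentiation gives $|\partial s|\le\frac43(\frac18+Cs)\le\frac12$ for large $t$. In particular $s\le d_y$.

Suppose that $d:=d_y(z)\le1$ and $s(z)\ge s(y)$. We compare $w_{s(y)}(y)$, $w_d(y)$, $w_d(z)$ and $w_{s(z)}(z)$ by \eqref{ws} and obtain
\[
\log\frac{s(z)}{s(y)}\le2\kappa\log\frac d{s(y)}+C.
\]
Therefore $s\le Cs(y)^{1/2}d_y^{1/2}$ wherever $d_y\le1$. The integral of $s(y)^{1/2}d_y^{-5/2}$ is bounded uniformly in $y$. Where $d_y\ge1$, we use $s\le1$. This proves \eqref{key}.
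\end{proof}

Next we construct the forms that spread the curvature. Fix $0\le\vartheta\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\vartheta(\cdot+n)=1$. Then $\vartheta(0)=\int\vartheta=1$.

\begin{lemma}\label{forms}
There are bounded functions $\Phi_\pm$, smooth on $\Cy\setminus\{0\}$ and tending to $0$ as $t\to+\infty$, such that
\[
\varpi_+:=*dG+\frac{d\theta}{2\pi}+d\Phi_+,\qquad\varpi_-:=-{*dG}+d\Phi_-
\]
satisfy $|\varpi_\pm(\partial_t)|\le\eps\,\varpi_\pm(\partial_\theta)$. Moreover, for $0<s\le1$, $j\ge1$ and $d=s+|z|$,
\begin{equation}\label{kern}
\begin{gathered}
|\partial^j(\eta_s*\Phi_\pm)|\le C_jd^{-j},\qquad|\partial^{j}(\eta_s*\varpi_\pm)|+|\partial^{j+1}(\eta_s*G)|\le C_jd^{-j-1},\\
\big|\eta_s*\varpi_\pm-1_{\{\mp t>0\}}\,d\theta/2\pi\big|\le Cd^{-1}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Choose an even function $\ell(t)$, smooth and positive for $t\ne0$, with $|\ell'|\le\eps$, such that $\ell=\eps|t|$ near $0$ and $\ell=2\pi$ for large $|t|$. For $t\neq0$ put $v_n=(\theta+2\pi n)/\ell(t)$ and
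\[
\varpi=\sum_{n\in\Z}\vartheta(v_n)\,dv_n=\sum_{n\in\Z}\frac{\vartheta(v_n)}{\ell}\,(d\theta-v_n\ell'\,dt).
\]
This form is closed and satisfies the required inequality. It has integral $1$ over each circle $t=\mathrm{const}\neq 0$, and it equals $d\theta/2\pi$ for large $|t|$. It also vanishes near every point $z\ne0$ with $t=0$.

Hence $\varpi_\pm:=1_{\{\mp t>0\}}\varpi$ are smooth closed forms on $\Cy\setminus\{0\}$. The period of $*dG$ over $t=\mathrm{const}$ is $0$ for $t<0$ and $-1$ for $t>0$. These circles generate the homology of $\Cy\setminus\{0\}$, so the primitives $\Phi_\pm$ exist.

Near $0$, the forms $\varpi_\pm$ are smooth functions of $\arg z$ times $d\arg z$, and $*dG+d\arg z/2\pi$ is smooth. So each $\Phi_\pm$ is there a smooth function of $\arg z$ plus a smooth function. In particular it is bounded, and the identities hold on $\Cy$ in the sense of distributions. At infinity $d\Phi_\pm$ decays exponentially with all derivatives, and we normalize the additive constants as stated.

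For $|z|\ge2s$, the bounds \eqref{kern} follow by differentiating the kernels. For $|z|\le2s$, we use that $d\Phi_\pm$, $dG$ and $\varpi_\pm$ are $O(1/|z|)$ and put the remaining derivatives on $\eta_s$.
\end{proof}

The function $s$ depends only on $w$, so we may now increase $t_0$. Write $\mu=\mu_+-\mu_-$. Since the end is expanding, we can choose $t_0\geq t_1+2$ such that
\[
|\mu|(\Cy)\le1,\qquad|\mu|(\Cy)\sup|\Phi_\pm|\le\eps/2,\qquad c_0:=a-\mu_-(\Cy)/2\pi\ge0.
\]
For a kernel $F$ put $F\star\mu=\int(\eta_{s(y)}*F)(\cdot-y)\,d\mu(y)$. On $\{t>t_0\}$ define the smooth functions
\[
\tilde w=G\star\mu+ct+u_0,\qquad\phi=\Phi_+\star\mu_++\Phi_-\star\mu_--u_0^*.
\]
By dominated convergence, $\phi\to0$ as $t\to\infty$. Since $c_0=c-\mu_+(\Cy)/2\pi$, Lemma \ref{forms} gives
\begin{equation}\label{omega}
\omega:=*d\tilde w+d\phi=\varpi_+\star\mu_++\varpi_-\star\mu_-+c_0\,d\theta,\qquad|\omega(\partial_t)|\le\eps\,\omega(\partial_\theta).
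\end{equation}

Choose $t_2\ge t_0+2$ with $|\phi|\le\eps$ for $t\ge t_2$. Multiply $w,\tilde w,\phi$ by a cutoff $\chi_0(t)$ that equals $0$ for $t\le t_2$ and $1$ for $t\ge t_2+1$, keeping the notation. We obtain metrics
\[
g=e^{2w}(dt^2+d\theta^2),\qquad\tilde g=e^{2\tilde w}(dt^2+d\theta^2)
\]
on all of $\Cy$, and the $\tilde g$-orthonormal frame
\[
e_1=e^{-\tilde w}(\cos\phi\,\partial_t+\sin\phi\,\partial_\theta),\qquad e_2=e^{-\tilde w}(-\sin\phi\,\partial_t+\cos\phi\,\partial_\theta).
\]
Its connection form is $\omega=*d\tilde w+d\phi$, that is, $\nabla e_1=\omega\otimes e_2$. Formula \eqref{omega} remains valid for $t\ge t_2+1$.

By \eqref{slope} and $c_0\geq0$, we have $\bar w'\ge0$ for $t\geq t_2+1$. Put
\[
\gamma_0=s^3\Big(\int d_y^{-3}\,d|\mu|(y)+\bar w'(t)+e^{-t}\Big)\quad\text{for }t>t_2+2.
\]
We set $\gamma_0=1$ for $t_2\le t\le t_2+2$, and $\gamma_0=0$ for $t<t_2$.

\begin{proposition}\label{smooth}
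\begin{enumerate}[a)]
\item The function $\gamma_0$ is bounded, belongs to $L^1(\tilde g)$, and tends to $0$ at infinity. For $t>t_2+2$ we have $|\tilde w+\log s|\le C$ and
\begin{equation}\label{symb}
s^j|\partial^j\tilde w|+s^j|\partial^j\phi|\le C_j\gamma_0^{\min\{j,3\}/3}\qquad(j\ge1).
\end{equation}
\item In the coordinates $\zeta$ given by $z=x+e^{-\tilde w(x)}\zeta$, the metric $\tilde g$ and the frame $(e_1,e_2)$ converge in $C^\infty_{\mathrm{loc}}(\R^2)$ to the Euclidean metric and its standard frame as $t(x)\to\infty$. In particular, $\tilde g$ is complete and has bounded geometry.
\item $\m(H_g,\cdot)=\m(H_{\tilde g},\cdot)$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) By \eqref{N},
\[
\tilde w(z)-w_{s(z)}(z)=\int\Big[N\Big(\frac{z-y}{s(z)}\Big)-N\Big(\frac{z-y}{s(y)}\Big)\Big]d\mu(y).
\]
The integrand vanishes unless $|z-y|\le\max\{s(z),s(y)\}$, and in that case $s(z)/s(y)\in[\frac12,2]$. So $|\tilde w+\log s|\le C$, and the area measure of $\tilde g$ is comparable to $s^{-2}dt\,d\theta$.

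The integrability of $\gamma_0$ now follows from \eqref{key} and $\int^\infty\bar w'e^{-\bar w/2}dt<\infty$. Its boundedness and decay follow from $s\to0$ and
\[
s(z)^3\int d_y(z)^{-3}\,d|\mu|(y)\le|\mu|(\{|y-z|\le1\})+s(z)^3.
\]
By \eqref{kern}, \eqref{omega} and \eqref{slope} we have $|\omega|\le\bar w'+C\int d_y^{-1}d|\mu|(y)$. Together with \eqref{kern} and $*d\tilde w=\omega-d\phi$, this gives
\[
|\partial^j\tilde w|+|\partial^j\phi|\le C_j\Big(\int d_y^{-j}\,d|\mu|(y)+e^{-t}+\delta_{j1}\bar w'\Big).
\]
We obtain \eqref{symb} from H\"older's inequality if $j\le3$, and from $s\le d_y$ if $j>3$.

b) By a), $|\partial e^{-\tilde w}|\le C\gamma_0^{1/3}\to0$. Hence $\tilde w-\tilde w(x)\to0$ locally uniformly in $\zeta$. The rest follows from \eqref{symb}, $\phi\to0$ and $s\to0$.

c) For large $t$ we have $w-\tilde w=\int N_y\,d\mu(y)$ with $N_y=N((\cdot-y)/s(y))$. The function $e^{4N_y}-1$ is supported in $|z-y|\le s(y)$, where $s\ge s(y)/2$, and it is at most $(s(y)/|z-y|)^{2/\pi}$. Its $L^1(\tilde g)$ norm is therefore bounded uniformly in $y$. Bounded geometry gives $\dom(H_{\tilde g})\subset L^\infty$. Now apply \eqref{jensen} and Proposition \ref{conf}.
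\end{proof}

We now stretch $e_1$ across a distant circle. For large $\tau$ let
\[
x=\tau+i0\in\Cy,\qquad\sigma=e^{-\tilde w(x)},\qquad\nu(\theta)=(\sigma^2+2-2\cos\theta)^{1/2},
\]
and define
\begin{gather*}
\alpha=\eps\int_0^{(t-\tau)/(\eps\nu(\theta))}\vartheta(v)\,dv,\qquad Z=e^\alpha e_1,\qquad\gamma=\gamma_0+1_{\{t>t_2\}}s^3d_x^{-3},\\
b_1=e^{-\tilde w}\partial_t\alpha\ge0,\qquad b_2=\chi_0(t-1)^2e^{-\tilde w}\omega(\partial_\theta)\ge0.
\end{gather*}
\emph{From now on, all constants and all bounds implicit in membership of a class are independent of $\tau$, and all norms refer to $\tilde g$.} By Lemma \ref{scale}, $\|\gamma\|_{L^1}+\|\gamma\|_{L^\infty}\le C$.

\begin{definition}
A \emph{word of length} $l\geq0$ is a product of $l$ of the operators $e_1,e_2$. For $j\ge0$, let $\F_j$ be the class of smooth functions $u$ such that
\[
|Du|\le C_D\,\gamma^{\min\{j+l,3\}/3}
\]
for every $l\geq 0$ and every word $D$ of length $l$. Here $\gamma^0=1$.
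\end{definition}

\begin{proposition}\label{field}
We have $e^\alpha\in\F_0$, and $\omega(e_1),\omega(e_2),\dv Z,b_1,b_2\in\F_1$. The functions $q_i=\sqrt{b_i}$ are Lipschitz, with $|dq_i|^2\le C\gamma$ almost everywhere. For all real tangent vectors $\xi$,
\begin{equation}\label{expand}
(\nabla_\xi Z,\xi)\ge b_1\big((Z,\xi)^2-\tfrac14|\xi|^2\big)+b_2\big(\tfrac34|\xi|^2-(Z,\xi)^2\big)-C\gamma|\xi|^2.
\end{equation}
\end{proposition}

\begin{proof}
On the support of $d\alpha$, the function $\nu$ is comparable to $d_x$. So $|\partial^j\alpha|\le C_jd_x^{-j}$, and $\alpha$ satisfies \eqref{symb} with $\gamma$ in place of $\gamma_0$. By the Leibniz rule, $e_i\tilde w$, $e_i\phi$ and $e_i\alpha$ belong to $\F_1$. As $\F_j\F_{j'}\subset\F_{j+j'}$, the first assertion follows.

Suppose that $k\ge0$ and $|\partial^jk|\le Cd_y^{-j-1}$ for $j=1,2$. Then
\[
|\partial k|^2\le C'k\,d_y^{-3}.
\]
This is Glaeser's inequality: apply Taylor's formula in the direction of $-\partial k$, with step a small constant times $|\partial k|d_y^3$. We use it for $\partial_t\alpha$, with $y=x$, and for each mollified kernel in $\omega(\partial_\theta)$. By the Cauchy--Schwarz inequality,
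\[
|\partial(\omega(\partial_\theta))|^2\le C\,\omega(\partial_\theta)\int d_y^{-3}\,d|\mu|(y).
\]
With \eqref{symb} we get $|db_i|^2\le Cb_i\gamma$, which proves the second assertion.

Write $\xi=\xi_1e_1+\xi_2e_2$. Then
\[
(\nabla_\xi Z,\xi)=e^\alpha\big(d\alpha(\xi)\xi_1+\omega(\xi)\xi_2\big).
\]
This vanishes for $t<t_2$ and is $O(\gamma|\xi|^2)$ for $t_2\le t\le t_2+2$. Let $t>t_2+2$. Since $|\nu'|\le1$, we have $|\partial_\theta\alpha|\le\eps\,\partial_t\alpha$. Together with \eqref{omega} and $|\phi|\le\eps$, this gives
\[
|d\alpha(\xi)-b_1\xi_1|\le2\eps b_1|\xi|,\qquad|\omega(\xi)-b_2\xi_2|\le2\eps b_2|\xi|.
\]
Now \eqref{expand} follows from $(Z,\xi)=e^\alpha\xi_1$ and $|\alpha|\le\eps=1/100$.
\end{proof}

\section{Main results: The multiplicity of the absolutely continuous spectrum}\label{sec:3}

We keep the setting of Section \ref{sec:2} and put
\[
H=H_{\tilde g},\qquad R=(H+1)^{-1},\qquad S=R^{11},\qquad p=-i\big(Z+\tfrac12\dv Z\big).
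\]
The field $Z$ is bounded, hence complete, so $p$ is essentially self-adjoint on $C_c^\infty$. By bounded geometry, $\dom(H^n)$ is the Sobolev space of order $2n$ \cite{Shu}. Thus $DR^n$ is bounded for all words $D$ of length at most $2n$. Commutators are computed on $\bigcap_n\dom(H^n)$, which is a core for $p$ and is preserved by $p$, $H$ and $R$. We write $\ad_pB=[p,B]$.

\begin{lemma}\label{schatten}
\begin{enumerate}[a)]
\item $\ad_p^jR^n\in\J^{3/j}$ for $j=1,2,3$ and $n\ge2j$. Also $(H+1)[p,R^n]\in\J^3$ for $n\ge3$.
\item $i[p,S]-11R^6\,i[H,p]\,R^6\in\J^1$.
\item For $q\in\{q_1,q_2\}$, we have $qR\in\J^6$ and $[R,qR^3],\,[p,qR^3]\in\J^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\D^l_j$ be the class of operators $\sum u_DD$, where $u_D\in\F_j$ and the words have length at most $l$. We have $H\in\D^2_0$, $p\in\D^1_0$, $[e_1,e_2]\in\D^1_1$ and $e_i\F_j\subset\F_{j+1}$. Therefore
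\[
\D^l_j\,\D^{l'}_{j'}\subset\D^{l+l'}_{j+j'},\qquad[\D^l_j,\D^{l'}_{j'}]\subset\D^{l+l'-1}_{j+j'+1}.
\]
We claim that for $P\in\D^{2l}_j$ with $1\le j\le3$,
\begin{equation}\label{sand}
R^nPR^{n'}\in\J^{3/j}\qquad\text{whenever }n,n'\in\Z,\ n+n'\ge l+2.
\end{equation}
Absorbing powers of $H+1$ into $P$, we may assume $n,n'\ge1$. Write $P$ as a sum of terms $DuD'$, with $u\in\F_j$ and words of lengths at most $2n-2$ and $2n'-2$. Each term contributes
\[
\big(R^nD(H+1)\big)\,(RuR)\,\big((H+1)D'R^{n'}\big).
\]
The outer factors are bounded, and $u\in L^{3/j}$. So \eqref{hs} proves the claim.

a) The operator $\ad_p^jR^n$ is a linear combination of products of $n+k$ factors $R$ and $k\le j$ factors $\ad_p^{j_i}H\in\D^2_{j_i}$, where $j_i\geq1$ and $\sum j_i=j$. Since $n+k\ge3k$, each product splits into $k$ operators of the form \eqref{sand}. H\"older's inequality gives the first assertion. The second follows in the same way.

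b) Put $B=i[H,p]\in\D^2_1$ and $X_n=R^nBR^{12-n}$. Then $i[p,S]=\sum_{n=1}^{11}X_n$. Since $[H,[H,B]]\in\D^4_3$,
\[
X_{n-1}-2X_n+X_{n+1}=R^{n+1}[H,[H,B]]R^{13-n}\in\J^1.
\]
So $X_n$ is affine in $n$ modulo $\J^1$, and the sum equals $11X_6$ modulo $\J^1$.

c) We have $q\in L^6$ and $|dq|\in L^2$. Use \eqref{hs}, part a), and the identities
\begin{align*}
[q,R]&=(dR)^*(dq)R-((dq)R)^*dR,\\
[p,qR^3]&=-i(Zq)R^3+qR\cdot(H+1)[p,R^3].\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{comm}
Let $\lambda_0>0$. Let $I\subset(\lambda_0/2,\infty)$ be a sufficiently small open interval around $\lambda_0$, and let $f\in C_c^\infty(\R)$ be real and supported sufficiently close to $\sqrt{\lambda_0/2}$. Put $W=R^6f(p)E_H(I)$. Then for every large $\tau$ there are self-adjoint operators $A$ and $Q$ with
\[
i[S,A]\ge W^*b_1W-Q,\qquad\|A\|+\|Q\|_1\le C.
\]
\end{proposition}

\begin{proof}
Let $E=E_H(I)$. By the smallness assumptions, there are smooth real functions $\chi_1,\chi_2$, constant outside a compact set, such that
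\[
\chi_1(p)f(p)=pf(p),\qquad\chi_2(S)E=HE,
\]
and $|\chi_1^2-\lambda_0/2|\le\lambda_0/10$ and $|\chi_2-\lambda_0|\le\lambda_0/10$ on $\R$. In particular,
\begin{equation}\label{pos}
\chi_1(p)^2-\tfrac14\chi_2(S)\ge\lambda_0/15,\qquad\tfrac34\chi_2(S)-\chi_1(p)^2\ge\lambda_0/15.
\end{equation}
Let $F'=f^2$ and $A_0=-EF(p)E$. Lemma \ref{expansion}\,b) and Lemma \ref{schatten}\,a),\,b) give
\begin{equation}\label{first}
i[S,A_0]-11\,W^*i[H,p]W\in\J^1.
\end{equation}

For $v=Wu$, integration by parts gives
\begin{align*}
\langle v,i[H,p]v\rangle&=2\re\int(\nabla_{\nabla v}Z,\nabla v)+\frac12\int(H\dv Z)|v|^2,\\
\int b_i|dv|^2&=\re\langle q_iv,q_iHv\rangle-\frac12\int(Hb_i)|v|^2.
\end{align*}
The functions $H\dv Z$ and $Hb_i$ are $O(\gamma)$. By \eqref{hs}, $\int\gamma(|v|^2+|dv|^2)$ is a trace class quadratic form in $u$. So \eqref{expand} yields, with $Q_1\in\J^1$,
\begin{equation}\label{second}
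\begin{split}
\tfrac12\langle v,i[H,p]v\rangle\ge{}&\Big(\|q_1Zv\|^2-\tfrac14\re\langle q_1v,q_1Hv\rangle\Big)\\
&+\Big(\tfrac34\re\langle q_2v,q_2Hv\rangle-\|q_2Zv\|^2\Big)-\langle u,Q_1u\rangle.
\end{split}
\end{equation}

Let $q\in\{q_1,q_2\}$ and $\hat q=qR^3$, and write $\equiv$ for equality modulo $\J^2$. By Lemma \ref{schatten} and Lemma \ref{expansion}\,a), the operators $R^2$, $R^3$, $\chi_2(S)$ commute with $f(p)$ and $\chi_1(p)$ modulo $\J^3$. By the same lemmas, $\hat q$ commutes with $\chi_1(p)$ and $\chi_2(S)$ modulo $\J^2$. Since $\J^6\J^3\subset\J^2$,
\[
qHW=\hat q(R^2-R^3)f(p)E\equiv\hat qf(p)R^3\chi_2(S)E\equiv\chi_2(S)\,qW.
\]
Since $q\dv Z\in L^2$ and $q[p,R^6]\in\J^2$, we also have
\[
-iqZW\equiv qpW\equiv\hat qR^3\chi_1(p)f(p)E\equiv\chi_1(p)\,qW.
\]

Insert these two relations into \eqref{second} and use \eqref{pos}. The $i$-th bracket is at least
\[
\frac{\lambda_0}{15}\|q_iv\|^2-C\|q_iv\|\,\|Lu\|-C\|Lu\|^2\ge\frac{\lambda_0}{20}\|q_iv\|^2-C'\|Lu\|^2
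\]
for some $L\in\J^2$. By \eqref{first}, a fixed positive multiple of $A_0$ has the required property.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\En$ be an expanding end of radius $\rho\in(0,\infty]$ of a complete surface of finite total curvature. Then
\[
\m(H_\En,\lambda)=\#\{n\in\Z:n^2<\lambda\rho^2\}\quad\text{for almost every }\lambda>0.
\]
\end{theorem}

\begin{proof}
\emph{The case $\rho=\infty$.} By \eqref{dec} and Proposition \ref{smooth}\,c), it suffices to prove $\m(H,\cdot)=\infty$ almost everywhere on each interval $I$ from Proposition \ref{comm}. Choose $f$ there with $f(\sqrt{\lambda_0/2})\ne0$.

Use the coordinates $z=x+\sigma\zeta$. Multiplication by $\sigma e^{\tilde w}$ identifies $L^2(\tilde g)$ with the functions in $L^2(\R^2)$ supported in the strip $|\zeta_2|<\pi/\sigma$. Extend $H$ and $p$ by zero on the orthogonal complement. With $\langle\zeta_2\rangle=(1+\zeta_2^2)^{1/2}$, put
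\[
\alpha_\infty=\eps\int_0^{\zeta_1/(\eps\langle\zeta_2\rangle)}\vartheta(v)\,dv,\qquad q_\infty^2=\frac1{\langle\zeta_2\rangle}\,\vartheta\Big(\frac{\zeta_1}{\eps\langle\zeta_2\rangle}\Big).
\]
By Proposition \ref{smooth}\,b), as $\tau\to\infty$ we have $Z\to e^{\alpha_\infty}\partial_{\zeta_1}$ in $C^\infty_{\mathrm{loc}}$, and $q_1\to q_\infty$ locally uniformly. Let $p_\infty$ be the generator belonging to the limit field, and let $H_\infty$ be the Euclidean Laplacian. Then $H\to H_\infty$ and $p\to p_\infty$ on the core $C_c^\infty(\R^2)$ of the limits, and hence in the strong resolvent sense.

Fix a smooth function $\varphi$ of norm $1$ supported in the unit disc. Its translates $\varphi_n=\varphi(\cdot-(0,3n))$, $n\geq1$, are orthonormal. For fixed $k$ and large $\tau$, the first $k$ of them lie in $L^2(\tilde g)$. By Bessel's inequality, $W^*b_1W$ then dominates the sum of the rank one operators given by the vectors $W^*q_1\varphi_n$, $n\le k$. We apply Lemma \ref{bs} to Proposition \ref{comm} and change variables from $S$ to $H$. For every open $U\subset I$ this gives
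\[
\sum_{n=1}^k\|E_H(U)f(p)R^6q_1\varphi_n\|^2\le C+C\int_U\min\{k,\m(H,\lambda)\}\,d\lambda,
\]
with $C$ independent of $k$, $U$ and $\tau$.

As $\tau\to\infty$, the vectors $f(p)R^6q_1\varphi_n$ converge to
\[
v_n=f(p_\infty)(H_\infty+1)^{-6}q_\infty\varphi_n,
\]
and their spectral measures converge weakly. Since $U$ is open,
\begin{equation}\label{limit}
\sum_{n=1}^k\|E_{H_\infty}(U)v_n\|^2\le C+C\int_U\min\{k,\m(H,\lambda)\}\,d\lambda.
\end{equation}
The integrand is bounded, so by outer regularity \eqref{limit} holds for all Borel sets $U\subset I$.

Now translate by $(0,3n)$ and let $n\to\infty$. Then $\alpha_\infty\to0$ in $C^\infty_{\mathrm{loc}}$, and $\sqrt{3n}\,q_\infty\to1$ locally uniformly. By strong resolvent convergence again,
\[
\sqrt{3n}\,v_n(\cdot+(0,3n))\longrightarrow v_\infty\ \text{ in }L^2,\qquad\widehat{v_\infty}(\xi)=f(\xi_1)(1+|\xi|^2)^{-6}\hat\varphi(\xi).
\]
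The analytic function $\hat\varphi$ is nonzero almost everywhere. For $\lambda\in I$, the circle $|\xi|^2=\lambda$ contains an arc on which $f(\xi_1)\ne0$. So if $U$ has positive measure,
\[
3n\|E_{H_\infty}(U)v_n\|^2\longrightarrow\|E_{H_\infty}(U)v_\infty\|^2>0.
\]
The left side of \eqref{limit} therefore diverges as $k\to\infty$. Thus $\int_U\m(H,\lambda)\,d\lambda=\infty$ for every $U\subset I$ of positive measure, which proves the claim.

\emph{The case $\rho<\infty$.} Here $a=0$, and we may take $t_0$ so large that $\mu\ge0$ and $\mu(\Cy)\le1$. By \eqref{rep},
\[
w-\bar w=G_0*\mu+O(e^{-t}).
\]
The function $e^{4|G_0|}-1$ is integrable on $\Cy$. Cut off $w$ and $\bar w$ as before. Since $\bar w$ is bounded, the Laplacian of $e^{2\bar w}(dt^2+d\theta^2)$ has the same domain as the flat one, and this domain lies in $L^\infty$. By \eqref{jensen} and Proposition \ref{conf}, we may replace $w$ by $\bar w$.

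The end then becomes $dr^2+\varrho(r)^2d\theta^2$ with $\varrho=e^{\bar w}$. Since $d\varrho/dr=d\bar w/dt$, the function $\varrho$ is concave and increases to $\rho$. The Laplacian is the direct sum over $n\in\Z$ of the half-line operators
\[
-\frac{d^2}{dr^2}+\frac{n^2}{\varrho^2}+\Big(\frac{\varrho''}{2\varrho}-\frac{\varrho'^2}{4\varrho^2}\Big).
\]
The potential is the sum of a function of bounded variation with limit $n^2/\rho^2$ and an integrable function. By Weidmann's theorem \cite{Wei}, such an operator has simple absolutely continuous spectrum above this limit and discrete spectrum below it. Summing over $n$ completes the proof.
\end{proof}

\section{Applications and examples}\label{sec:4}

\subsection{Applications}

\begin{corollary}\label{cor:pos}
Let $(M,g)$ be a complete noncompact surface with $K\ge0$, not necessarily orientable. Then $\sigma_\ac(H_g)=[0,\infty)$. If $\rho_\En$ denotes the radius of the end $\En$, then for almost every $\lambda>0$,
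\[
\m(H_g,\lambda)=\sum_\En\#\{n\in\Z:n^2<\lambda\rho_\En^2\}.
\]
\end{corollary}

\begin{proof}
In the oriented case all ends are expanding, so we can combine Theorem \ref{main} with \eqref{dec}. The only nonorientable examples are flat M\"obius bands, whose end is a flat half-cylinder.
\end{proof}

\begin{corollary}\label{cor:cv}
Let $(M,g)$ be a complete noncompact surface with $\int|K|\,dA<\infty$ and $\int K\,dA<2\pi\chi(M)$. Then the absolutely continuous part of $H_g$ is unitarily equivalent to the Laplacian of the Euclidean plane.
\end{corollary}

\begin{proof}
By \eqref{gb}, some end has $a>0$, and hence infinite radius. By Theorem \ref{main} and \eqref{dec}, the multiplicity is infinite almost everywhere on $(0,\infty)$, whatever the other ends are.
\end{proof}

On a complete oriented surface, the Hodge star and the Hodge decomposition give $\m(H_g^{(j)},\cdot)=\binom2j\m(H_g,\cdot)$ for the Hodge-Laplacian $H^{(j)}_g$ on $j$-forms. So both corollaries extend to all degrees.

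\subsection{Examples}

Corollary \ref{cor:pos} applies to the graph of any smooth convex function on $\R^2$. Finite total curvature alone is not sufficient: the end $dr^2+e^{-2r^2}d\theta^2$ has $a=0$, and separation of variables gives the potentials $r^2-1+n^2e^{2r^2}$. So its spectrum is discrete.

The rest of this section shows that the dimension cannot be raised.

\begin{theorem}\label{three}
There is a complete metric on $\R^3$ with $\Ric\ge0$ whose Hodge-Laplacian has no absolutely continuous spectrum in any degree.
\end{theorem}

Products with flat tori then give examples in all higher dimensions. The construction repeatedly doubles a compact region and confines the odd forms by a thin neck. The alternation of copying and collapsing is inspired by Bru\`e, Naber and Semola \cite{BNS}. The use of trace class barriers goes back to Simon and Spencer \cite{SS}.

Let $h_\circ$ be the unit round metric on $S^2$. Let $\MM$ be the class of complete metrics on $\R^3$ with $\Ric\ge0$ that equal $dr^2+\varrho(r)^2h_\circ$ outside a compact set. Here $r$ is an increasing function of $|x|$, and $\varrho$ is concave with $0<\varrho'\le1$. Recall that $dr^2+\varrho^2h$ has $\Ric\geq0$ if $\varrho''\le0$ and $\varrho'^2\le K_h$. Our first lemma is a variant of a lemma of Colding and Naber \cite[Lemma 2.1]{CN}.

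\begin{lemma}\label{neck}
Let $a\geq0$, and let $(h_s)_{s\in[0,1]}$ be a smooth path of metrics on $S^2$ of equal area, with $K_{h_s}>a^2$. Suppose that $\varrho>0$ and that, for large $r$,
\begin{equation}\label{profile}
\varrho'=a+1/\log r\ \text{ if }a>0,\qquad\varrho'=1/(r\log^2r)\ \text{ if }a=0.
\end{equation}
Then for every large $r_1$ there is a metric that equals $dr^2+\varrho^2h_0$ for $r\le r_1$, equals $dr^2+\varrho^2h_1$ for large $r$, and has $\Ric>0$ for $r\ge r_1$. It is invariant under all common isometries of the $h_s$.
\end{lemma}

\begin{proof}
By Moser's argument, pulling back $h_s$ by an isotopy makes the area form independent of $s$. Using gradient fields makes the isotopy equivariant. It is undone at the end by a diffeomorphism preserving $r$. So we may assume that $h_s^{-1}\partial_sh_s$ is trace free.

For the metric $dr^2+\varrho^2h_{s(r)}$ and unit vectors $Y$ tangent to $S^2$, the Riccati, Codazzi and Gauss equations give
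\begin{gather*}
\Ric(\partial_r,\partial_r)=-2\varrho''/\varrho+O(s'^2),\qquad\Ric(\partial_r,Y)=O(|s'|/\varrho),\\
\Ric(Y,Y)=(K_{h_s}-\varrho'^2)/\varrho^2-\varrho''/\varrho+O(|s''|+s'^2+|s'|\varrho'/\varrho).
\end{gather*}
Take $s(r)=\beta(\delta\log\log r-\delta\log\log r_1)$, where $\beta$ is smooth and increases from $0$ to $1$ on $[0,1]$. Then $|s'|+r|s''|\le C\delta/(r\log r)$. By \eqref{profile}, $\varrho\le Cr$ and $-\varrho''/\varrho\ge c(r\log r)^{-2}$ for large $r$.

For small $\delta$ and large $r_1$, the radial and tangential terms are thus at least $c'(r\log r)^{-2}$ and $c'\varrho^{-2}$, with $c'>0$ independent of $\delta$. The mixed term is at most $C\delta/(\varrho\, r\log r)$ in absolute value. So $\Ric>0$ if $\delta$ is small.
\end{proof}

Let $\iota(x)=(-x_1,-x_2,x_3)$.

\begin{lemma}\label{double}
For $g\in\MM$ and a closed ball $B\subset\R^3$, there is an $\iota$-invariant $g'\in\MM$ such that a translation maps $(B,g)$ isometrically into $(\{x_1>0\},g')$.
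\end{lemma}

\begin{proof}
For $b\ge1/\sqrt3$ consider the convex cone
\[
\mathcal K_b=\{x_4\ge(x_1^2/3+b^2x_2^2+b^2x_3^2)^{1/2}\}\subset\R^4.
\]
Its link $\partial\mathcal K_b\cap S^3$ has positive definite second fundamental form, so its Gauss curvature exceeds $1$. The part of $\mathcal K_b$ in the unit ball is convex and lies in a box with two sides of length $2$ and two of length $2/b$. So the link has area $O(1/b)$.

Take $r_0$ in the warped region of $g$, beyond $B$, and a small $a\in(0,\varrho'(r_0))$. Increase $b$ from $1/\sqrt3$ until the area of the link first equals $4\pi a^2$. Then rotate the cone in the $(x_1,x_4)$-plane by $45^\circ$ towards the negative $x_1$-axis.

The half-angle of the cone in this plane is $60^\circ$, so the vertical direction stays in its interior. Thus all these cones are epigraphs of convex, positively homogeneous functions on $\R^3$, smooth away from $0$. The last function, $P$, satisfies $P(-e)<0$, where $e=(1,0,0)$.

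Parametrize the links by $x/|x|$ and rescale them to area $4\pi$. This gives a path $h_s$ with $h_0=h_\circ$ and $K_{h_s}>a^2$, such that $a^2h_1$ is the link of the graph of $P$. Continue $\varrho$ concavely beyond $r_0$ so that \eqref{profile} holds, and apply Lemma \ref{neck}. Farther out, where $\varrho'^2<K_{h_1}$, bend $\varrho$ concavely to an affine function of slope $a$. After a ray-preserving diffeomorphism, we have a metric $g''$ with $\Ric\geq0$ that equals $g$ on $B$ and $|dx|^2+dP^2$ outside a compact set.

Next consider the convex functions
\[
P(x-e),\qquad P(\iota x-e),\qquad C(|x|-2),
\]
with $C$ large. The first is strictly the largest at $e$, and the second at $-e$. The third exceeds the others by at least $1$ near infinity and is strictly the smallest at $0$. Let $F$ be their regularized maximum, defined by convolving $\max:\R^3\to\R$ with a radial mollifier of small support.

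Then $F$ is convex, $\iota$-invariant and smooth away from $\pm e$. Its graph has nonnegative sectional curvature, agrees near the two vertices with copies of the graph of $P$, and is a round cone near infinity. Dilate the graph by a large factor, and replace neighbourhoods of the vertices by a translate of $g''$ and its image under $\iota$. This is $g'$.
\end{proof}

\begin{lemma}\label{barrier}
Let $g'\in\MM$ be $\iota$-invariant, let $B'$ be compact, and let $j\ge1$. There are an $\iota$-invariant metric $g^+\in\MM$ equal to $g'$ on $B'$, an open ball $\Omega$ centred at $0$, and a radial $0\le\chi\in C_c^\infty(\Omega)$ equal to $1$ on $B'$, with the following property. For every complete metric equal to $g^+$ on $\Omega$, the operators
\[
D=d+d^*,\qquad E=E_D([-j,j]),\qquad J=\tfrac12\chi(1-\iota^*)
\]
on $L^2$ forms satisfy $\|E[D,J]E\|_1\le1/j$.
\end{lemma}

\begin{proof}
Continue $\varrho$ concavely beyond $B'$ so that \eqref{profile} holds with $a=0$. Then $\varrho$ is bounded. Let $X$ generate the rotations about the $x_3$-axis. On the ellipsoid with semi-axes $\delta,\delta,1$, rescaled to area $4\pi$, we have $|X|=O(\sqrt\delta)$. Choose such a metric $h_1$ with $\sup\varrho\cdot\sup|X|_{h_1}\le1/(6j)$.

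By Lemma \ref{neck}, pass from $h_\circ$ to $h_1$ through ellipsoids of revolution. Keep $dr^2+\varrho^2h_1$ on a neck $r_2\le r\le r_2+L+4$, and then pass back to $h_\circ$. This defines $g^+$. Let $\Omega$ contain the neck.

Let $u$ be a smooth form supported in the neck with $\iota^*u=-u$, and let $u_s$ be its pullback by the rotation through the angle $s$. Cartan's formula for the Lie derivative $\mathcal L_X$ gives
\[
2\|u\|^2=\Big|\int_0^\pi\langle\mathcal L_Xu_s,u\rangle\,ds\Big|\le\frac\pi{6j}\|u\|\big(\|du\|+\|d^*u\|\big).
\]
Since $\|Du\|^2=\|du\|^2+\|d^*u\|^2$, it follows that $\|u\|\le\|Du\|/(2j)$.

Put $\Pi=(1-\iota^*)/2$. Choose $\beta(r)$ supported in $[r_2+1,r_2+L+3]$ and equal to $1$ on $[r_2+2,r_2+L+2]$, with $|\beta'|\le2$. The metric on the neck has bounds on all derivatives that are independent of $L$. Interior elliptic estimates therefore give $|u(x)|\le C\|u\|$ for $u\in\operatorname{Im}E$ and $x$ in the support of $\beta$. Hence $\beta\Pi E\in\J^2$ and $\||d\beta|E\|_2\le C_1$. Here $C_1$ depends neither on $L$ nor on the metric outside $\Omega$.

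As in \cite{BGM}, we use that $D$ commutes with $E$ and that $[D,\beta]$ is Clifford multiplication by $d\beta$:
\[
\|\beta\Pi E\|_2\le\frac1{2j}\|D\beta\Pi E\|_2\le\frac12\|\beta\Pi E\|_2+\frac{C_1}{2j}.
\]
So $\|\beta\Pi E\|_2\le C_1$. Let $\chi$ decrease from $1$ to $0$ inside $\{\beta=1\}$, with $|d\chi|\le2/L$. Then
\[
E[D,J]E=(\beta\Pi E)^*[D,\chi](\beta\Pi E)
\]
has trace norm at most $2C_1^2/L$. Take $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Start with the Euclidean metric $g_1$ and a closed ball $B_1$ centred at $0$. Given $(g_j,B_j)$, apply Lemma \ref{double}, and then Lemma \ref{barrier} with $B'$ the translate of $B_j$. Pull back by a compactly supported diffeomorphism that equals this translation on $B_j$.

We obtain $g_{j+1}\in\MM$ with $g_{j+1}=g_j$ on $B_j$, together with $\Omega_j$, $J_j$ and an involution $\iota_j$ such that $\iota_j(B_j)\cap B_j=\emptyset$. Let $B_{j+1}$ be a closed ball containing $\Omega_j$ and the balls of radius $j$ about $0$ for both $g_1$ and $g_{j+1}$. The limit metric is complete and has $\Ric\ge0$. The estimate of Lemma \ref{barrier} holds for it for every $j$.

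Suppose that its operator $D$ has absolutely continuous spectrum. Then there is a unit vector $u$ whose spectral measure has a bounded, compactly supported density. Put $u_t=e^{-itD}u$. By Rosenblum's lemma \cite[Section XI.3, Lemma 1]{RS},
\[
\int_\R|\langle u_t,Qu_t\rangle|\,dt\le C_u\|Q\|_1\qquad(Q\in\J^1).
\]
By local compactness, $\langle u_t,J_ju_t\rangle\to0$ as $t\to\infty$. Integrating its derivative gives $\langle u,J_ju\rangle\le C_u/j$ for large $j$. On the other hand,
\[
\langle u,J_ju\rangle\ge\tfrac14\|u-\iota_j^*u\|_{L^2(B_j)}^2\longrightarrow\tfrac14,
\]
because the $B_j$ exhaust $\R^3$ and $\iota_j(B_j)\cap B_j=\emptyset$. This is a contradiction. So $D$, and with it $D^2$, has purely singular spectrum.
\end{proof}

\appendix
\section{Two commutator lemmas}

The first lemma is a Schatten class form of the commutator expansion used in propagation estimates; compare \cite{SiSo}.

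\begin{lemma}\label{expansion}
Let $p$ be self-adjoint and $B$ bounded. Suppose that the commutators below, defined as forms on $\dom(p)$, are bounded.
\begin{enumerate}[a)]
\item If $F'\in C_c^\infty(\R)$, then $\|[F(p),B]\|_r\le C_F\|[p,B]\|_r$ for $r\geq1$.
\item If $F'=f^2$ with $f\in C_c^\infty(\R)$, then
\[
\big\|[F(p),B]-f(p)[p,B]f(p)\big\|_1\le C_f\|\ad_p^3B\|_1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X(s,s')=e^{isp}[p,B]e^{is'p}$, and write $F'(\lambda)=\int k(s)e^{is\lambda}ds$ with $k$ a Schwartz function. Duhamel's formula gives
\[
[F(p),B]=\int k(s)\int_0^1X(vs,(1-v)s)\,dv\,ds.
\]
This proves a). For b), write $f(\lambda)=\int k_0(s)e^{is\lambda}ds$, so that $k=k_0*k_0$ and
\[
f(p)[p,B]f(p)=\iint k_0(s)k_0(s')X(s,s')\,ds\,ds'.
\]
In both integrals, $X$ may be replaced by its symmetrization in the two arguments. Taylor's formula gives
\[
\big\|X(s,s')+X(s',s)-2X(\tfrac{s+s'}2,\tfrac{s+s'}2)\big\|_1\le\tfrac14(s-s')^2\|\ad_p^3B\|_1.
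\]
So both integrals differ from $\int k(s)X(s/2,s/2)\,ds$ by at most $C_f\|\ad_p^3B\|_1$ in trace norm.
\end{proof}

The second lemma is a local form of the Berger--Shaw inequality \cite{BS}, without the sharp constant. The proof follows Voiculescu's method \cite{Voi}.

\begin{lemma}\label{bs}
Let $S,A,Q$ be bounded and self-adjoint, with $Q\in\J^1$. Let $v_1,\dots,v_k$ be vectors such that
\[
\langle u,i[S,A]u\rangle\ge\sum_{n=1}^k|\langle v_n,u\rangle|^2-\langle u,Qu\rangle\quad\text{for all }u.
\]
Then for every bounded Borel set $U$,
\[
\sum_{n=1}^k\|E_S(U)v_n\|^2\le\|Q\|_1+\|A\|\int_U\min\{k,\m(S,\lambda)\}\,d\lambda.
\]
\end{lemma}

\begin{proof}
Let $\mathscr K$ be the reducing subspace for $S$ generated by the vectors $E_S(U)v_n$. On $\mathscr K$, the operator $S$ is a direct sum of at most $k$ operators of multiplication by $\lambda$, on spaces $L^2(\nu_l)$ with finite measures $\nu_l$. Each $\nu_l$ is carried by a set $U_l$, which is the union of a Lebesgue null set and the set where the density of $\nu_l$ is positive. Thus
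\[
\sum_l|U_l|\le\int_U\min\{k,\m(S,\lambda)\}\,d\lambda.
\]

Given $\delta>0$, choose for each $l$ finitely many disjoint intervals of length at most $\delta$. We can arrange that their total length is at most $|U_l|+\delta$ and that they carry all but $\delta$ of the mass of $\nu_l$. Let $\Pi_\delta$ be the projection onto the span of their indicator functions in $\bigoplus_l L^2(\nu_l)$. Testing on continuous functions shows that $\Pi_\delta$ converges strongly to the projection onto $\mathscr K$ as $\delta\to0$. In particular, $\Pi_\delta v_n\to E_S(U)v_n$.

For the rank one projection belonging to one interval, the commutator with $S$ has trace norm at most the length of the interval. Hence
\[
\sum_n\|\Pi_\delta v_n\|^2-\|Q\|_1\le\tr(\Pi_\delta\,i[S,A])=\tr(i[\Pi_\delta,S]A)\le\|A\|\sum_l(|U_l|+\delta).
\]
Let $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM} F.~Bei, B.~G\"uneysu, J.~M\"uller, \emph{Scattering theory of the Hodge-Laplacian under a conformal perturbation}, J. Spectr. Theory 7 (2017); arXiv:1407.0630.

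\bibitem{BS} C.~A.~Berger, B.~I.~Shaw, \emph{Selfcommutators of multicyclic hyponormal operators are always trace class}, Bull. Amer. Math. Soc. 79 (1973).

\bibitem{BM} H.~Brezis, F.~Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).

\bibitem{BNS} E.~Bru\`e, A.~Naber, D.~Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).

\bibitem{Car} G.~Carron, \emph{D\'eterminant relatif et la fonction Xi}, Amer. J. Math. 124 (2002).

\bibitem{CN} T.~H.~Colding, A.~Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013); arXiv:1108.3244.

\bibitem{Don} H.~Donnelly, \emph{Spectrum of the Laplacian on asymptotically Euclidean spaces}, Michigan Math. J. 46 (1999).

\bibitem{DG} H.~Donnelly, N.~Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. 293 (1992).

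\bibitem{Esc} J.~F.~Escobar, \emph{On the spectrum of the Laplacian on complete Riemannian manifolds}, Comm. Partial Differential Equations 11 (1986).

\bibitem{EF} J.~F.~Escobar, A.~Freire, \emph{The spectrum of the Laplacian of manifolds of positive curvature}, Duke Math. J. 65 (1992).

\bibitem{GT} B.~G\"uneysu, A.~Thalmaier, \emph{Scattering theory without injectivity radius assumptions, and spectral stability for the Ricci flow}, Ann. Inst. Fourier 70 (2020).

\bibitem{HPW} R.~Hempel, O.~Post, R.~Weder, \emph{On open scattering channels for manifolds with ends}, J. Funct. Anal. 266 (2014); arXiv:1202.0333.

\bibitem{Hu1} A.~Huber, \emph{On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. 32 (1957).

\bibitem{Hu2} A.~Huber, \emph{Vollst\"andige konforme Metriken und isolierte Singularit\"aten subharmonischer Funktionen}, Comment. Math. Helv. 41 (1966/67).

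\bibitem{IS} K.~Ito, E.~Skibsted, \emph{Scattering theory for Riemannian Laplacians}, J. Funct. Anal. 264 (2013); arXiv:1109.1925.

\bibitem{Kum} H.~Kumura, \emph{Limiting absorption principle on manifolds having ends with various measure growth rate limits}, Proc. London Math. Soc. 107 (2013).

\bibitem{LZ} Z.~Lu, D.~Zhou, \emph{On the essential spectrum of complete non-compact manifolds}, J. Funct. Anal. 260 (2011); arXiv:1003.2502.

\bibitem{MS} W.~M\"uller, G.~Salomonsen, \emph{Scattering theory for the Laplacian on manifolds with bounded curvature}, J. Funct. Anal. 253 (2007).

\bibitem{RS} M.~Reed, B.~Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{Shu} M.~A.~Shubin, \emph{Spectral theory of elliptic operators on noncompact manifolds}, Ast\'erisque 207 (1992).

\bibitem{SiSo} I.~M.~Sigal, A.~Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. 126 (1987).

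\bibitem{SS} B.~Simon, T.~Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. 125 (1989).

\bibitem{Voi} D.~Voiculescu, \emph{A note on quasitriangularity and trace-class self-commutators}, Acta Sci. Math. (Szeged) 42 (1980).

\bibitem{Wang} J.~Wang, \emph{The spectrum of the Laplacian on a manifold of nonnegative Ricci curvature}, Math. Res. Lett. 4 (1997).

\bibitem{Wei} J.~Weidmann, \emph{Zur Spektraltheorie von Sturm-Liouville-Operatoren}, Math. Z. 98 (1967).

\bibitem{Xav} F.~Xavier, \emph{Convexity and absolute continuity of the Laplace-Beltrami operator}, Math. Ann. 282 (1988).

\end{thebibliography}

\end{document}
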